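\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{natbib}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\kB}{\mathfrak{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hyp}[1]{\mathbf{(H_{#1})}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\title{From the stationary density to the drift of a stochastic differential equation driven by a fractional Brownian motion: sharp regularity and minimax adaptive estimation}
\author{Claude}
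\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the stationary density of a contractive additive fractional SDE is exactly $1/H-1$ derivatives smoother than the drift, and that it determines any gradient drift. For $s$-smooth gradient drifts which are affine outside a ball, we then prove that the minimax rate of estimation from $n$ observations with a fixed time step is $n^{-s/(2s+d+2/H-2)}+n^{H-1}$. This holds for every $H\in(0,1)$, $d\ge1$ and $s>1$, and the rate is attained adaptively.
\end{abstract}

\medskip
\noindent\textit{AMS classification (2020)}: 60G22, 60H10, 62G05, 62M09.

\section{Introduction}

Let $X$ be the stationary $\R^d$-valued solution of
\begin{equation}\label{eq:model}
X_t=X_0+\int_0^t b(X_u)\,du+\sigma B^H_t,
\end{equation}
where $b$ is a contractive drift, $\sigma$ is an invertible matrix and $B^H$ is a two-sided fractional Brownian motion with Hurst parameter $H\in(0,1)$. We write $f_b$ for the density of $X_0$. The data are $X_\Delta,\dots,X_{n\Delta}$, with a fixed step $\Delta>0$. Such data give direct access to $f_b$, whereas the unknown of the model is $b$. We ask what $f_b$ says about $b$, and how fast $b$ can be learned.

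When $H=1/2$, $\sigma=I$ and $b=-\nabla V$, the link is the Gibbs formula $f_b\propto e^{-2V}$. Nonparametric inference for more general diffusions observed with a fixed step rests on the generator. Minimax rates in dimension one are due to \citet{GHR}, and \citet{Nickl} treats a multivariate model.

When $H\ne1/2$, there is no generator on $\R^d$ and the Gibbs formula fails \citep[see for instance][]{GCM}. The stationary regime was constructed by \citet{Hairer}. \citet{BKPV} built an adaptive estimator of $f_b$, and their rates were improved by \citet{ANPS}, who identify the lack of a description of the map $b\mapsto f_b$ as the obstacle to lower bounds. Three questions about this map motivate the present work.

The first is regularity. \citet[Remark~1]{BKPV} conjectured that $f_b$ has one more derivative than $b$. \citet{LPS} proved that it has at least as many. At finite times and for drifts of regularity $s<1$, \citet{AGRT} obtained every order below $s+1/H-1$ in the $L^1$-Besov scale. The second is identifiability. \citet{PTV} estimate a parametric drift under the assumption that the invariant law determines the parameter. They verify it for perturbations of the Ornstein--Uhlenbeck equation, and note that the Brownian criterion, which covers all gradients, has no evident fractional version. The third is nonparametric estimation of $b$. The available methods \citep{Saussereau,CM} need a continuous record or a vanishing step. To our knowledge no rate is known for a fixed step.

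We address the three questions for all $H$ and $d$. The key exponent is
\[
\gamma=\frac1H-1 .
\]
We prove that $f_b$ gains exactly $\gamma$ derivatives over $b$, so that the conjecture is true for $H<1/2$ and false for $H>1/2$. This comes from a substitute for the Gibbs formula: if $\sigma=I$ and $b=-\nabla V$, then at high frequencies
\[
\log f_b=-2^{1/(2H)}\,\Gamma\Big(1+\frac1{2H}\Big)\,|\nabla|^{2-1/H}V+\text{a smoother term}.
\]
Next we prove that $f_b$ determines $b$ among gradients. If the drifts are affine outside a ball, the map $b\mapsto f_b$ is bi-Lipschitz from $L^2$ to the Sobolev space of order $\gamma$. Our main statistical result is that the minimax rate for such drifts of smoothness $s>1$ is
\begin{equation}\label{eq:rate}
\phi_n(s)=n^{-\frac{s}{2s+2\gamma+d}}+n^{-(1-H)},
\end{equation}
and that it is attained without knowing $s$ and without logarithmic loss. The estimator only uses the empirical measure of the sample. The lower bound holds for all estimators, so the time ordering of the observations cannot improve the rate.

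Section~\ref{sec:model} contains the model and the probabilistic results. The statistical framework, the estimator and its properties are given in Sections~\ref{sec:frame}, \ref{sec:proc} and~\ref{sec:results}. The probabilistic results are proved in Section~\ref{sec:proofs1} and the statistical ones in Section~\ref{sec:proofs2}.

\section{Model and probabilistic background}\label{sec:model}

\subsection{Model}

Fix $0<\alpha<L$ and $\kappa\in(0,1)$. The first three assumptions below are those of \citet{BKPV}.

\medskip
\noindent$\Hyp1$ \textit{(stability)} $\langle b(x)-b(y),x-y\rangle\le-\alpha|x-y|^2$ for all $x,y$.

\noindent$\Hyp2$ \textit{(Lipschitz bound)} $b$ is $L$-Lipschitz and $|b(0)|\le L$.

\noindent$\Hyp3$ \textit{(nondegeneracy)} $\det\sigma\neq0$.

\noindent$\Hyp4$ \textit{(minimal smoothness)} $b$ is $C^1$ and $|\nabla b(x)-\nabla b(y)|\le L|x-y|^\kappa$ for all $x,y$.

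\medskip
\noindent They are in force unless otherwise stated. The law of the stationary solution is then unique \citep{Hairer}.

We use Littlewood--Paley blocks $\Pi_jg=K_j*g$, $j\ge0$, with real even kernels and $\sum_j\Pi_j=\mathrm{Id}$. A function \emph{has frequency} $N=2^j$ if its Fourier transform is supported in $\{N/2\le|\xi|\le2N\}$, or in $\{|\xi|\le2\}$ when $N=1$. Thus $K_j$ has frequency $2^j$. The H\"older--Zygmund and Sobolev norms are
\[
\|g\|_{\cC^a}=\sup_j2^{ja}\|\Pi_jg\|_\infty,\qquad \|g\|_{\bH^a}^2=\sum_j4^{ja}\|\Pi_jg\|_2^2 .
\]
For non-integer $a>0$, $\cC^a$ is the usual H\"older space.

Fix $r_0>0$. Let $\kB$ be the convex set of drifts that satisfy $\Hyp1$, $\Hyp2$, $\Hyp4$ and have the form
\[
b=-\nabla(V_0+\varphi),\qquad V_0\text{ a polynomial of degree }2,\qquad \varphi=0\text{ on }\{|x|\ge r_0\}.
\]
Both $V_0$ and $\varphi$ are unknown. For $s\ge1+\kappa$ and $\Lambda>0$, set $\kB(s,\Lambda)=\{b\in\kB:\|\varphi\|_{\cC^{s+1}}\le\Lambda\}$. As $\kappa$ is arbitrary, every $s>1$ is covered. We write $\|\cdot\|$ for the $L^2$ norm on $\{|x|\le r_0+1\}$. On differences of elements of $\kB$, any larger ball gives an equivalent norm.

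\subsection{Regularity of the stationary density}

Let $P_tg(x)=\e\,g(x-t^H\sigma G)$ with $G\sim\mathcal N(0,I)$, and let $Q=\int_0^1P_t\,dt$. This is the Fourier multiplier with symbol
\[
\mathfrak q(\xi)=\int_0^1e^{-t^{2H}|\sigma^\top\xi|^2/2}\,dt .
\]
The symbol is smooth and positive. For $|\xi|\ge1$ it equals $2^{1/(2H)}\Gamma(1+\frac1{2H})|\sigma^\top\xi|^{-1/H}$ up to a Schwartz function. Hence $Q$ is elliptic of order $-1/H$.

\begin{Theorem}\label{thm:reg}
There is $\eps=\eps(H,\kappa)>0$ with the following property. Let $s\ge1+\kappa$ and $\nabla b\in\cC^{s-1}$. Then $f_b$ is positive, $f_b\in\cC^{s+\gamma}$, and
\begin{equation}\label{eq:gibbs}
\log f_b+Q\dv b\in\cC^{s+\gamma+\eps}_{\rm loc}.
\end{equation}
Moreover $\sup_j2^{j(s+\gamma)}\|\Pi_jf_b\|_2$ is bounded uniformly over $b\in\kB(s,\Lambda)$.
\end{Theorem}

\begin{Corollary}\label{cor:sharp}
Let $b\in\kB$ and $s\ge1+\kappa$. Then $f_b\in\cC^{s+\gamma}_{\rm loc}$ if and only if $b\in\cC^s_{\rm loc}$.
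\end{Corollary}

\begin{Remark}
$\rhd$ If $H>1/2$, then $\gamma<1$. Any $b\in\kB$ of regularity exactly $s$ is then a counterexample to the conjecture of \citet{BKPV}.

\noindent$\rhd$ If $H<1/2$, then $\gamma>1$, and Theorem~\ref{thm:reg} proves the conjecture for $s>1$, with global H\"older bounds on $\nabla b$. For drifts that are only Lipschitz, see Remark~\ref{rem:lip}.
\end{Remark}

\subsection{Identifiability and stability}

\begin{Theorem}\label{thm:ident}
Let $b=-\nabla V$ and $b'=-\nabla V'$ be $C^1$ drifts satisfying $\Hyp1$ and $\Hyp2$, but not necessarily $\Hyp4$. Let $X,X'$ be the stationary solutions driven by the same noise. Then
\[
\alpha\,\e|X_0-X_0'|^2\le\int(V'-V)(f_b-f_{b'}).
\]
Moreover, $f_b=f_{b'}$ implies $b=b'$.
\end{Theorem}

\begin{Theorem}\label{thm:stab}
There is $C>0$ such that, for all $b,b'\in\kB$,
\[
C^{-1}\|b-b'\|\le\|f_b-f_{b'}\|_{\bH^\gamma}\le C\|b-b'\| .
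\]
\end{Theorem}

\begin{Remark}
$\rhd$ By Theorem~\ref{thm:ident}, Assumption $\mathbf{(I_w)}$ of \citet{PTV} holds for every family of distinct contractive gradient drifts. In dimension one every drift is a gradient.

\noindent$\rhd$ The gradient structure cannot be dropped. For $d=2$, $\sigma=I$ and $b(x)=-x+x^\perp$, the law of $X_0$ is centered, Gaussian and rotation invariant. It is therefore also produced by $-\lambda x$ for some $\lambda>0$.
\end{Remark}

\section{Adaptive framework}\label{sec:frame}

The parameters $H$, $\sigma$, $\Delta$ and the class $\kB$ are known. The risk of an estimator $\tilde b$, that is, of a measurable function of $(X_\Delta,\dots,X_{n\Delta})$, is
\[
R_n(\tilde b,b)=\big(\e\|\tilde b-b\|^2\big)^{1/2}.
\]
A sequence is the minimax rate over $\kB(s,\Lambda)$ if it is comparable to $\inf_{\tilde b}\sup_{b\in\kB(s,\Lambda)}R_n(\tilde b,b)$ as $n\to\infty$. An estimator is adaptive if it attains this rate for all $s\ge1+\kappa$ and $\Lambda>0$ simultaneously.

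\section{Estimation procedure}\label{sec:proc}

We first estimate $f_b$ by soft thresholding of whole frequency blocks, in the spirit of \citet{Cai}:
\[
y_j=\frac1n\sum_{k=1}^nK_j(\cdot-X_{k\Delta}),\qquad
\lambda_j=\frac{2\|K_j\|_2}{\sqrt n},\qquad
\hat f=\sum_{j:\,2^j\le n}\Big(1-\frac{\lambda_j}{\|y_j\|_2}\Big)_+y_j .
\]
No constant of the model enters $\hat f$. We then use the minimum distance principle, as \citet{PTV} do in the parametric case. Let $\hat b\in\kB$ satisfy
\begin{equation}\label{eq:bhat}
\|f_{\hat b}-\hat f\|_{\bH^\gamma}\le\inf_{b'\in\kB}\|f_{b'}-\hat f\|_{\bH^\gamma}+\frac1n .
\end{equation}
By Theorem~\ref{thm:stab}, $\hat b$ can be chosen in a countable dense subset of $\kB$, hence measurably.

\section{Results}\label{sec:results}

Set $\beta_H=\min(1,2-2H)$. The notation $\lesssim$ hides constants that may depend on $H$, $d$, $\sigma$, $\alpha$, $L$, $\kappa$, $r_0$, $\Delta$, and on $s$, $\Lambda$ and auxiliary exponents where these appear. They never depend on $b$, on $n$ or on a frequency.

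\subsection{Properties of the density estimator}

The stochastic error splits into a part of the size met with independent data and a long-memory part which is smooth.

\begin{Proposition}\label{prop:stoc}
Let $2^j\le n$. On a suitable probability space, $y_j-\Pi_jf_b=Z_j+U_j$, where for every $A>0$
\[
\e\big(\|Z_j\|_2-\lambda_j\big)_+^2\lesssim n^{-1}2^{-jA},\qquad
\e\|U_j\|_2^2\lesssim n^{-\beta_H}2^{-j(2\gamma+\kappa)} .
\]
\end{Proposition}

\begin{Theorem}\label{thm:oracle}
Under $\Hyp1$--$\Hyp4$, we have the oracle inequality
\[
\e\|\hat f-f_b\|_{\bH^\gamma}^2\lesssim\sum_{j\ge0}4^{j\gamma}\min\Big(\|\Pi_jf_b\|_2^2,\frac{2^{jd}}n\Big)+n^{-\beta_H}.
\]
\end{Theorem}

\subsection{The minimax rate for the drift}

\begin{Theorem}\label{thm:main}
Let $H\in(0,1)$, $d\ge1$, $s\ge1+\kappa$ and $\Lambda>0$, and let $\phi_n(s)$ be given by~\eqref{eq:rate}. For $n$ large enough,
\[
\phi_n(s)\lesssim\inf_{\tilde b}\sup_{b\in\kB(s,\Lambda)}R_n(\tilde b,b)\le\sup_{b\in\kB(s,\Lambda)}R_n(\hat b,b)\lesssim\phi_n(s).
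\]
\end{Theorem}

\begin{Remark}
$\rhd$ The first term of $\phi_n(s)$ is the rate of an inverse problem with degree of ill-posedness $\gamma$, and it deteriorates as $H\to0$. The second is the price of long memory, and it deteriorates as $H\to1$. It dominates when $s(2H-1)>(1-H)(d+2\gamma)$.

\noindent$\rhd$ Any density estimator can be plugged into~\eqref{eq:bhat}. Hence $\phi_n(s)$ is also the minimax rate for $f_b$ in $\bH^\gamma$.

\noindent$\rhd$ The affine behavior at infinity plays the role of the bounded state space in \citet{GHR} and \citet{Nickl}. We do not treat general tails, non-convex potentials, or the computation of $\hat b$.
\end{Remark}

\section{On the map from the drift to the stationary density}\label{sec:proofs1}

\subsection{Sketch of proof}

We study the response of $f_b$ to a perturbation $g$ of the drift with frequency $N$. The process needs a time $N^{-1/H}$ to travel one wavelength. What $g$ did much earlier than that is averaged out, and over such a short time the noise dominates the drift. The response should therefore be close to $-\dv(f_bQg)$, which is the content of Proposition~\ref{prop:param}.

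To prove it, we extract from the noise a few independent Gaussian variables, each acting on a short time window, and integrate over them with everything else frozen. Short windows are a known route to Besov regularity of densities \citep{Romito,AGRT}. Here they are also placed inside the trajectory. Theorem~\ref{thm:reg} follows by a telescoping argument of the kind used in paradifferential calculus. Theorem~\ref{thm:stab} follows from ellipticity and injectivity, along a classical scheme for inverse problems \citep[see][]{SU}.

We use the following facts \citep[see][Chapter~2]{BCD}. If $g$ has frequency $N\ge2$, then
\[
\|\nabla^mg\|_p\lesssim N^m\|g\|_p,\qquad\|g\|_\infty\lesssim N^{d/p}\|g\|_p,\qquad\|P_tg\|_p\lesssim e^{-cN^2t^{2H}}\|g\|_p,
\]
so that $\|Qg\|_p\lesssim N^{-1/H}\|g\|_p$. Functions in $\cC^a$ with $a>\gamma$ are multipliers of $\bH^\gamma$. Finally, for $a>0$,
\begin{equation}\label{eq:sum}
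\|\nabla^mu_j\|_p\lesssim2^{j(m-a)}\ \text{ for all }m,j\ge0
\quad\Longrightarrow\quad
\Big\|\Pi_i\sum_ju_j\Big\|_p\lesssim2^{-ia}.
\end{equation}
We write $O(N^{-\infty})$ for a quantity that is $O(N^{-A})$ for every $A$.

\subsection{Part 1: splitting the noise}

Let $w:\R\to\R^d$ be continuous with polynomial growth. There is a unique path $X(w)$ of polynomial growth such that $(X-w)'=b(X)$; by $\Hyp1$, it is the limit of the solutions started from $0$ at time $-T$. The value $X_t(w)$ only depends on the increments of $w$ before $t$. The stationary solution is $X(W)$, where $W=\sigma B^H$. For two pairs $(b,w)$ and $(\bar b,\bar w)$, differentiating $|(X-w)-(\bar X-\bar w)|$ gives
\begin{equation}\label{eq:path}
|X_t-\bar X_t|\le|w_t-\bar w_t|+\int_{-\infty}^te^{-\alpha(t-u)}\big(L|w_u-\bar w_u|+|(b-\bar b)(\bar X_u)|\big)\,du .
\end{equation}
Taking $\bar w=0$ and $\bar b=b$, we see that all moments of $\sup_{|t|\le1}|X_t(W)|$ are bounded.

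Let $J_{u,t}$ solve $\partial_tJ_{u,t}=\nabla b(X_t)J_{u,t}$ with $J_{u,u}=I$, so that $|J_{u,t}|\le e^{-\alpha(t-u)}$ for $u\le t$. The derivatives of $X_t$ in a direction $h$ of the noise and in a direction $g$ of the drift are
\begin{equation}\label{eq:deriv}
D_hX_t=h(t)+\int_{-\infty}^tJ_{u,t}\nabla b(X_u)h(u)\,du,\qquad
Y_t=\int_{-\infty}^tJ_{u,t}\,g(X_u)\,du .
\end{equation}
Define the vector field $\cK_bg$ by $\langle\psi,\cK_bg\rangle=\e[\psi(X_0)\cdot Y_0]$. If $b$ and $b+g$ satisfy our assumptions, then in the sense of distributions
\begin{equation}\label{eq:response}
f_{b+g}-f_b=-\int_0^1\dv\cK_{b+\theta g}\,g\;d\theta .
\end{equation}

Fix smooth functions $\zeta,\tilde\zeta:\R\to[0,1]$. The first has compact support in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. The second equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put $\zeta_{u,\tau}(t)=\zeta((t-u)/\tau)$, and define $\tilde\zeta_{u,\tau}$ likewise. We call $\tau^H\zeta_{u,\tau}$ a \emph{bump} and $\tau^H\tilde\zeta_{u,\tau}$ a \emph{step}, with center $u$ and width $\tau$. A bump is \emph{dyadic} if $\tau=2^{-l}$ with $l\in\mathbb N$, and $u\in\tau\mathbb Z$.

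\begin{Lemma}\label{lem:split}
There is $c_0=c_0(H)>0$ with the following property. Let $(h_i)$ consist of finitely many distinct dyadic bumps and at most two further bumps or steps. Then $W$ can be realized, up to an additive constant, as
\[
W=W^\circ+c_0\sum_ih_i\,\sigma G_i,
\]
where the $G_i$ are i.i.d.\ $\mathcal N(0,I)$ and $W^\circ$ is an independent continuous centered Gaussian process.
\end{Lemma}

\begin{proof}
We may take $d=1$ and $\sigma=1$. Let $|h|_a^2=\int|\xi|^{2a-2}|\widehat{h'}(\xi)|^2d\xi$. If $v$ is piecewise constant with compact support, then $\Var(\int v\,dB^H)=c\int|\xi|^{1-2H}|\hat v|^2$. Hence
\[
\Big(\int vh'\Big)^2\lesssim|h|_{H+1/2}^2\,\Var\Big(\int v\,dB^H\Big).
\]
The norm $|\cdot|_{H+1/2}$ of a bump or a step is finite and does not depend on its center or width.

Let $h^{(l)}$ be a combination of dyadic bumps of width $2^{-l}$, whose coefficients have Euclidean norm $x_l$. Interpolating between $a=0$ and $a=2$ gives $|h^{(l)}|_a\lesssim2^{l(a-H-1/2)}x_l$ for $a\in[0,2]$. For $l\le l'$, the inner product of $h^{(l)}$ and $h^{(l')}$ for $|\cdot|_{H+1/2}$ is thus at most
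\[
|h^{(l)}|_{H+1}|h^{(l')}|_H\lesssim2^{-(l'-l)/2}x_lx_{l'}.
\]
It follows that $|\sum a_ih_i|_{H+1/2}^2\lesssim\sum a_i^2$. By duality, $c_0^2\sum_i(\int vh_i')^2\le\Var(\int v\,dB^H)$ for some $c_0(H)$. The difference of the two sides is a nonnegative quadratic form in $v$, which we take as the covariance of the increments of $W^\circ$. It is dominated by that of $B^H$, so $W^\circ$ has a continuous version with polynomial growth.
\end{proof}

A superscript $\circ$ will mark a quantity evaluated with the relevant $G_i$ set to $0$.

Consider the noise $w+\sum_iz_i\eta_i$, where $z_i\in\R^d$ and the $\eta_i$ are one or two functions that are bounded by $1$ and vanish before a time $t_0$. For $\tau\le1$, $t\le t_0+2\tau$ and $u\le t$, formula~\eqref{eq:deriv}, $\Hyp4$ and Duhamel's formula give
\begin{equation}\label{eq:window}
\begin{gathered}
|\partial_{z_i}X_t-\eta_i(t)I|\lesssim\tau,\qquad
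|\partial_zX_t(z)-\partial_zX_t(0)|\lesssim\tau|z|^\kappa,\\
|J_{u,t}(z)-J_{u,t}(0)|\lesssim\tau|z|^\kappa e^{-\alpha(t-u)} .
\end{gathered}
\end{equation}
Fix a dyadic $\tau_*\le1/2$ such that the first bound is at most $1/2$ for $\tau=\tau_*$.

For $N\ge1$, let $\cS_N$ be the class of smooth functions whose derivatives of order $m$ are $O(N^m)$, for every $m\ge0$. It is stable under sums and products.

\begin{Lemma}\label{lem:macro}
For each $w$, the variable $X_0(w+c_0\tau_*^H\zeta_{0,\tau_*}\sigma G)$ has a density $q_w$, and the following hold.
\begin{itemize}
\item[(i)] $\exp(-C|x-X_0(w)|^2)\lesssim q_w(x)\lesssim1$. Hence $f_b=\e\,q_{W^\circ}$ is bounded, and bounded below on each ball, uniformly in $b$.
\item[(ii)] If $|w_t-\bar w_t|\le\eta(1+|t|)$ for all $t$, then $\|q_w-q_{\bar w}\|_\infty\lesssim\eta^\kappa$.
\item[(iii)] If $\nabla b,g\in\cS_N$, then $\|\nabla^mf_b\|_p+\|\nabla^m\cK_bg\|_p\lesssim N^m$ for $m\ge0$ and $1\le p\le\infty$.
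\end{itemize}
\end{Lemma}

\begin{proof}
The map $T_w(z)=X_0(w+\zeta_{0,\tau_*}z)$ satisfies $|\nabla T_w-I|\le1/2$, so it is a diffeomorphism of $\R^d$. Thus $q_w=(\mathfrak n/\det\nabla T_w)\circ T_w^{-1}$, where $\mathfrak n$ is a fixed Gaussian density. This gives (i).

For (ii) we may assume $\eta\le1$. By~\eqref{eq:path}, $\|T_w-T_{\bar w}\|_\infty\lesssim\eta$, so the inverses also differ by $O(\eta)$. By~\eqref{eq:deriv} and $\Hyp4$, $|\nabla T_w(z)-\nabla T_{\bar w}(\bar z)|\lesssim(\eta+|z-\bar z|)^\kappa$. The claim follows.

For (iii), note that $NX$ solves an equation with noise $Nw+\zeta_{0,\tau_*}Nz$ and drift $Nb(\cdot/N)$. All derivatives of positive order of this drift are bounded. By Gronwall's lemma on the window, $\nabla T_w$ and $Y_0$ belong to $\cS_N$ as functions of $z$, and hence as functions of $x=T_w(z)$. We have $\cK_bg=\e[q_{W^\circ}\,Y_0\circ T_{W^\circ}^{-1}]$. The derivatives of order $m$ of $f_b$ and $\cK_bg$ are therefore bounded by $CN^m\e[(1+|T_{W^\circ}^{-1}|)^mq_{W^\circ}]$. This last expectation is bounded in $L^1\cap L^\infty$.
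\end{proof}

Let $\delta\in(0,1/4)$, and let $\tau_N$ be the largest number $2^{-l}$ not exceeding $N^{-(1-\delta)/H}$. In exponents, $C$ denotes a constant that depends only on $H$.

\begin{Lemma}\label{lem:osc}
Let $N$ be large and $\tau=\tau_N$. Let $X$ be driven by $w+c_0\tau^H(\zeta_{u,\tau}\sigma G_1+\tilde\zeta_{u,\tau}\sigma G_2)$. If $g$ is bounded with frequency $N$ and $F$ is bounded and measurable, then, uniformly in $w$,
\[
\big|\e[g(X_u)F(X_{u+\tau})]\big|\lesssim N^{-1/H-\kappa+C\delta}\,\e|g(X_u)F(X_{u+\tau})|+O(N^{-\infty})\|g\|_\infty\|F\|_\infty .
\]
When $F=1$, the same bound holds with the step removed from the noise.
\end{Lemma}

\begin{proof}
Let $G=(G_1,G_2)$. By~\eqref{eq:window}, we can write $(X_u,X_{u+\tau})=x^\circ+\tau^HA\,\Xi(G)$. Here $A$ and $A^{-1}$ are bounded matrices, $\Xi(0)=0$, and
\[
|\nabla\Xi(v)-I|\lesssim\min\big(\tau,\;\tau^{1+H\kappa}(1+|v|)\big).
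\]
So $\Xi$ is a diffeomorphism. Set $\eta=\tau^{1+H\kappa}N^{3\delta}$, which is at most $\min(1,N^{-1/H-\kappa+C\delta})$. If $|\Xi(v)|\le N^\delta$, then $|\Xi(v)|^2-|v|^2$ and $\det\nabla\Xi(v)-1$ are $O(\eta)$. On the ball of radius $N^\delta$, the ratio of the densities of $G$ and $\Xi(G)$ is thus $1+O(\eta)$. Both laws give mass $O(N^{-\infty})$ to the complement of this ball.

Up to the stated error, we may therefore replace $\Xi(G)$ by $G$. The pair is then Gaussian, and the conditional covariance of its first component given the second is at least $c\tau^{2H}I$. Since $g$ has frequency $N$, its conditional expectation is $O(e^{-c'N^{2\delta}})\|g\|_\infty$. Without the step, the same proof applies to $X_u$ alone.
\end{proof}

Apply Lemma~\ref{lem:osc} to $g=K_i(x-\cdot)$, conditionally on $W^\circ$. Since $\e|K_i(x-X_0)|\lesssim1$ by Lemma~\ref{lem:macro}(i) and $\delta$ is arbitrary, we obtain
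\begin{equation}\label{eq:rough}
\|f_b\|_{\cC^a}\lesssim1\qquad\text{for all }a<1/H+\kappa .
\end{equation}

\begin{Remark}\label{rem:lip}
For $C^1$ drifts that do not satisfy $\Hyp4$, Lemma~\ref{lem:macro}(i), Lemma~\ref{lem:osc} and~\eqref{eq:rough} hold with $\kappa=0$, by the same proofs. By mollification and~\eqref{eq:path}, Assumptions $\Hyp1$--$\Hyp3$ alone give $f_b\in\cC^a$ for all $a<1/H$. In particular $f_b$ is $C^2$ when $H<1/2$.
\end{Remark}

\subsection{Part 2: the principal part of the linear response}

\begin{Proposition}\label{prop:param}
Let $\cR_bg=\cK_bg-f_bQg$. There is $\eps=\eps(H,\kappa)\in(0,1)$ such that, for $p\in\{2,\infty\}$, $M=2^i$ and $g$ of frequency $N$,
\[
\|\Pi_i\cR_bg\|_p\lesssim\max(M,N)^{-1/H-\eps}\|g\|_p .
\]
If $a$ is an affine vector field whose coefficients have norm $|a|$, then $\|\Pi_i\cK_ba\|_2\lesssim M^{-1/H-\eps}|a|$.
\end{Proposition}

\begin{proof}
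By duality, it suffices to bound $\langle\psi,\cR_bg\rangle$ for $\psi$ of frequency $M$ with $\|\psi\|_{p'}=\|g\|_p=1$. Let $g^*(x)=N^{-1}\sup_{|y|\le1/N}|\nabla g(x+y)|$. Writing $g$ as its convolution with a Schwartz function rescaled by $N$ shows that $\|g^*\|_p\lesssim1$. Since $f_b$ is bounded, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\e\big[|\psi(X_0)|\,(|g|+g^*)(X_u)\big]\lesssim1\qquad\text{for all }u .
\end{equation}
We may thus assume that $\max(M,N)$ is large. Since $\|\psi\|_\infty\|g\|_\infty\lesssim(MN)^d$, events of probability $O(\max(M,N)^{-\infty})$ can be discarded. We have
\[
\langle\psi,\cK_bg\rangle=\int_0^\infty I(t)\,dt,\qquad I(t)=\e\big[\psi(X_0)\cdot J_{-t,0}\,g(X_{-t})\big].
\]

\paragraph{Step 1: $M\le N^2$ and $t\ge\tau:=\tau_N$.}
Extract a bump and a step with center $u=-t$ and width $\tau$, and write $J_{u,0}=J_{u+\tau,0}J_{u,u+\tau}$. By~\eqref{eq:window} and~\eqref{eq:holder}, after discarding $\{|G|>N^\delta\}$, replacing $J_{u,u+\tau}$ by $J^\circ_{u,u+\tau}$ costs $O(e^{-\alpha t}\tau^{1+H\kappa}N^\delta)$. After time $u+\tau$, the increments of $W$ are those of $W^\circ$. Given $W^\circ$, both $X_0$ and $J_{u+\tau,0}$ are therefore functions of $X_{u+\tau}$. Lemma~\ref{lem:osc} and~\eqref{eq:holder} yield
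\[
|I(t)|\lesssim e^{-\alpha t}N^{-1/H-\kappa+C\delta}.
\]

\paragraph{Step 2: $M\le N^2$ and $t\le\tau_N$.}
Let $G'=t^{-H}(B^H_0-B^H_{-t})$. Discard the event $\{\sup_{[-1,0]}|b(X)|>N^\delta\}$. Then, for $\delta$ small,
\[
N|X_{-t}-(X_0-t^H\sigma G')|\le N^{1+\delta}\tau_N\le N^{-\gamma+C\delta}\le1 .
\]
Also $J_{-t,0}=I+O(\tau_N)$. By~\eqref{eq:holder},
\[
I(t)=\e\big[\psi(X_0)\cdot g(X_0-t^H\sigma G')\big]+O(N^{-\gamma+C\delta}).
\]

We now show that $X_0$ and $G'$ are almost independent. Extract the bump with center $0$ and width $\tau_*$. It is constant on $[-t,0]$, so $G'$ is a linear function of $W^\circ$. Gaussian regression gives $W^\circ=W^{\circ\circ}+\rho\,\sigma G'$, with $W^{\circ\circ}$ independent of $G'$ and
\[
\rho(u)=\tfrac12t^{-H}\big(|u+t|^{2H}-|u|^{2H}-t^{2H}\big),\qquad|\rho(u)|\lesssim t^{H'}(1+|u|),
\]
where $H'=\min(H,1-H)$. The density of $X_0$ given $G'=v$ is $\e\,q_{W^{\circ\circ}+\rho\sigma v}$. By Lemma~\ref{lem:macro}(ii), it differs from $f_b$ by $O(t^{\kappa H'}(1+|v|))$ in the supremum norm. Hence
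\[
I(t)=\langle\psi,f_bP_tg\rangle+O\big(N^{-\gamma+C\delta}+\tau_N^{\kappa H'}\big).
\]
Integrate over $t\le\tau_N$, add Step~1, and use $\|\int_{\tau_N}^1P_tg\,dt\|_p=O(N^{-\infty})$. For $\delta$ small we get $\eps_1>0$ such that
\[
|\langle\psi,\cR_bg\rangle|\lesssim N^{-1/H-\eps_1}\qquad\text{if }M\le N^2 .
\]
Choose $\eps_2\in(0,1)$ with $(1+\eps_2)(1/H+\eps_1/2)\le1/H+\eps_1$. The proposition then holds for $M\le N^{1+\eps_2}$, with any $\eps\le\eps_1/2$.

\paragraph{Step 3: $M>N^{1+\eps_2}$.}
Only the frequencies of $f_b$ of order $M$ contribute to $\langle\psi,f_bQg\rangle$. By~\eqref{eq:rough}, this term is $O(M^{-1/H-\kappa/2})$.

To bound $\e[\psi(X_0)\cdot Y_0]$, extract the bump with center $0$ and width $\tau=\tau_M$, now with $\delta$ small compared with $\eps_2$. On $\{|G|\le M^\delta\}$ we have $|X_u-X_u^\circ|\lesssim M^{2\delta-1}=o(1/N)$ for $u\le0$, and $X_u=X_u^\circ$ for $u\le-\tau$. On this event, \eqref{eq:window} gives
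\[
|Y_0-Y_0^\circ|\lesssim\tau M^{(2\delta-1)\kappa}\int_{-\infty}^0e^{\alpha u}|g(X_u)|\,du+NM^{2\delta-1}\int_{-\tau}^0g^*(X_u)\,du .
\]
By~\eqref{eq:holder},
\[
\e\big[|\psi(X_0)||Y_0-Y_0^\circ|\big]\lesssim M^{-1/H+C\delta}(M^{-\kappa}+N/M),
\]
and in particular $\e[|\psi(X_0)||Y_0^\circ|]\lesssim1$. Since $Y_0^\circ$ is a function of $W^\circ$, Lemma~\ref{lem:osc} applied to $\psi$ gives $|\e[\psi(X_0)\cdot Y_0^\circ]|\lesssim M^{-1/H-\kappa+C\delta}$. As $N/M\le M^{-\eps_2/2}$, a small $\delta$ completes the proof of the first claim.

The bound on $\e[\psi(X_0)\cdot Y_0]$ also applies to an affine $g=a$ with $|a|=1$, taking $N=1$ and $p=2$. Indeed, the moment bounds on $X$ give~\eqref{eq:holder} and control the discarded terms. This proves the second claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg} and Corollary~\ref{cor:sharp}}

Let $b_j=\sum_{i\le j}\Pi_ib$, $g=\Pi_{j+1}b$ and $N=2^{j+1}$. We have $\|g\|_p\lesssim N^{-s}$ for $p=\infty$. If $b\in\kB(s,\Lambda)$, this also holds for $p=2$, because $g=-\Pi_{j+1}\nabla\varphi$ and $\varphi$ has compact support. Below, $p$ is any exponent for which the bound has just been stated.

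There is $j_0$ such that, for $j\ge j_0$ and $\theta\in[0,1]$, the drift $b^\theta=b_j+\theta g$ satisfies our assumptions with constants $\alpha/2$ and $CL$. Moreover $\nabla b^\theta\in\cS_N$. Let $f^\theta$ be its stationary density. By~\eqref{eq:response},
\begin{equation}\label{eq:dtheta}
\partial_\theta f^\theta=-f^\theta Q\dv g+r^\theta,\qquad r^\theta=-\dv\cR_{b^\theta}g-\nabla f^\theta\cdot Qg .
\end{equation}
Sum the bounds of Proposition~\ref{prop:param} over $i$, using $1/H>1$, and bound $\nabla f^\theta$ by~\eqref{eq:rough}. This gives $\|r^\theta\|_p\lesssim N^{-s-\gamma-\eps}$. Lemma~\ref{lem:macro}(iii) gives the crude bound $\|\nabla^{m'}r^\theta\|_p\lesssim N^{m'+1-s}$ for every $m'$. We apply the interpolation inequality $\|\nabla^mr\|_p\lesssim\|r\|_p^{1-m/m'}\|\nabla^{m'}r\|_p^{m/m'}$ with $m'$ large, and obtain
\[
\|\nabla^mr^\theta\|_p\lesssim N^{m-s-\gamma-\eps/2}\qquad\text{for all }m .
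\]
Since $f^\theta\in\cS_N$, \eqref{eq:dtheta} now gives $\|\nabla^m(f_{b_{j+1}}-f_{b_j})\|_p\lesssim N^{m-s-\gamma}$. By~\eqref{eq:path}, $f_{b_j}\to f_b$ weakly. Therefore~\eqref{eq:sum} yields $\|\Pi_if_b\|_p\lesssim2^{-i(s+\gamma)}$.

Dividing~\eqref{eq:dtheta} by $f^\theta$ and integrating in $\theta$, we get
\[
\log f_{b_{j+1}}-\log f_{b_j}+Q\dv g=\int_0^1\frac{r^\theta}{f^\theta}\,d\theta .
\]
On each ball, $f^\theta$ is bounded below, so the derivatives of order $m$ of the right-hand side are $O(N^{m-s-\gamma-\eps/2})$. Multiply by a cutoff, sum over $j\ge j_0$ and apply~\eqref{eq:sum}. As $\log f_{b_{j_0}}+Q\dv b_{j_0}$ is smooth, this proves~\eqref{eq:gibbs}, with $\eps/2$ in place of $\eps$.

One direction of the corollary is contained in the theorem. For the other, let $f_b\in\cC^{s+\gamma}_{\rm loc}$, and suppose that $\varphi\in\cC^{s'+1}$ for some $s'\in[1+\kappa,s)$. Put $s''=\min(s,s'+\eps)$, with $\eps$ as in the theorem. By~\eqref{eq:gibbs}, $Q\dv\nabla\varphi\in\cC^{s''+\gamma}_{\rm loc}$. The operator $Q\dv\nabla$ is elliptic of order $1-\gamma$ and $\varphi$ has compact support, so $\varphi\in\cC^{s''+1}$. Starting from $s'=1+\kappa$, we reach $s$ in finitely many steps. \qed

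\subsection{Proof of Theorem~\ref{thm:ident}}

The argument adds two convexity inequalities, much as in the uniqueness theorem of \citet{HK}. The process $Z=X-X'$ is stationary and $C^1$, with $\dot Z=-\nabla V(X)+\nabla V'(X')$. Since $\e|Z_t|^2$ is constant, $\e[Z\cdot\dot Z]=0$. By strong convexity,
\[
-\nabla V(X)\cdot Z\le V(X')-V(X)-\tfrac\alpha2|Z|^2,\qquad
\nabla V'(X')\cdot Z\le V'(X)-V'(X')-\tfrac\alpha2|Z|^2 .
\]
Adding and taking expectations gives the stated inequality. If $f_b=f_{b'}$, then $Z\equiv0$, so $b(X_0)=b'(X_0)$ almost surely. Since $f_b>0$ (Lemma~\ref{lem:macro}(i) and Remark~\ref{rem:lip}), $b=b'$. \qed

\subsection{Proof of Theorem~\ref{thm:stab}}

Write $g=b'-b=a-\nabla\varphi$, with $a$ affine and $\varphi$ supported in $\{|x|\le r_0\}$. Then $\|g\|\asymp|a|+\|\nabla\varphi\|_2$. Set
\[
\bar f=\int_0^1f_{b+\theta g}\,d\theta,\qquad \|g\|_-=|a|+\|\nabla\varphi\|_{\bH^{-\eps/3}},
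\]
with $\eps$ as in Proposition~\ref{prop:param}.

\paragraph{Step 1: ellipticity.}
For $\tilde b\in\kB$, Proposition~\ref{prop:param} gives
\[
2^{i/H}\|\Pi_i\cR_{\tilde b}\nabla\varphi\|_2\lesssim2^{-i\eps/3}\sum_j2^{-2j\eps/3}\|\Pi_j\nabla\varphi\|_2 .
\]
Together with the affine case, this shows that $\cR_{\tilde b}\nabla\varphi$ and $\cK_{\tilde b}a$ are $O(\|g\|_-)$ in $\bH^{\gamma+1}$. By~\eqref{eq:rough}, $\bar f$ and $\nabla\bar f$ are multipliers of $\bH^\gamma$. Hence $\|\nabla\bar f\cdot Q\nabla\varphi\|_{\bH^\gamma}\lesssim\|\nabla\varphi\|_{\bH^{-1}}$, and~\eqref{eq:response} gives
\[
\big\|f_{b'}-f_b-\bar f\,Q\dv\nabla\varphi\big\|_{\bH^\gamma}\lesssim\|g\|_- .
\]
The upper bound in the theorem follows.

Let $\chi$ be a smooth cutoff equal to $1$ on $\{|x|\le r_0+1\}$. Then $\chi/\bar f$ is a multiplier of $\bH^\gamma$. The kernel of $Q$ is smooth and rapidly decreasing away from the origin, so $\|(1-\chi)Q\dv\nabla\varphi\|_{\bH^\gamma}\lesssim\|g\|_-$. By Plancherel's theorem, $\|\nabla\varphi\|_2\lesssim\|Q\dv\nabla\varphi\|_{\bH^\gamma}+\|g\|_-$. Altogether,
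\begin{equation}\label{eq:garding}
\|g\|\lesssim\|f_{b'}-f_b\|_{\bH^\gamma}+\|g\|_- .
\end{equation}

\paragraph{Step 2: positivity.}
Let $X^\theta$ and $Y^\theta$ be the processes attached to the drift $b^\theta=b+\theta g$ and the direction $g$. The process $Y^\theta$ is stationary, $\e|Y_0^\theta|^2\lesssim\e|g(X_0^\theta)|^2\lesssim\|g\|^2$, and
\begin{equation}\label{eq:Y}
\dot Y^\theta=\nabla b^\theta(X^\theta)Y^\theta+g(X^\theta).
\end{equation}
Since $\e[Y^\theta\cdot\dot Y^\theta]=0$, $\Hyp1$ gives $\e[g(X_0^\theta)\cdot Y_0^\theta]\ge\alpha\e|Y_0^\theta|^2$. Write $g=\nabla v$, where $v+\varphi$ is a polynomial vanishing at $0$. By~\eqref{eq:response},
\[
\alpha\int_0^1\e|Y_0^\theta|^2d\theta\le\langle v,f_{b'}-f_b\rangle .
\]
For $\rho\ge1$, split $v$ using $\chi_\rho=\chi(\cdot/\rho)$. Poincar\'e's inequality gives $\|\chi_\rho v\|_2\le C_\rho\|g\|$. For the other part we have $|\nabla((1-\chi_\rho)v)|\lesssim\|g\|(1+|x|)\one_{|x|\ge\rho}$, and we use~\eqref{eq:response} again. Thus, for some $\theta$ and all $\rho\ge1$,
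\begin{equation}\label{eq:Ysmall}
\e|Y_0^\theta|^2\lesssim C_\rho\|g\|\,\|f_{b'}-f_b\|_2+\rho^{-1}\|g\|^2 .
\end{equation}

Let $\psi$ be a smooth vector field with compact support. The field $\tilde\psi=\psi/f_{b^\theta}$ is bounded and Lipschitz, uniformly in $b^\theta\in\kB$. Also $\e|X^\theta_u-X^\theta_0|^2\lesssim u^{2H}$ for $u\in[0,1]$. For $t\in(0,1]$ we therefore have
\[
\langle\psi,g\rangle=\frac1t\int_0^t\e[\tilde\psi(X^\theta_u)\cdot g(X^\theta_u)]\,du
=\e\Big[\tilde\psi(X^\theta_0)\cdot\frac1t\int_0^tg(X^\theta_u)\,du\Big]+O(t^H\|g\|).
\]
Integrating~\eqref{eq:Y} over $[0,t]$, we conclude that
\begin{equation}\label{eq:weak}
|\langle\psi,g\rangle|\le C_\psi\big(t^{-1}(\e|Y_0^\theta|^2)^{1/2}+t^H\|g\|\big).
\end{equation}

\paragraph{Step 3: compactness.}
Suppose that $\|f_{b'}-f_b\|_{\bH^\gamma}/\|g\|\to0$ along a sequence of pairs in $\kB$. By~\eqref{eq:Ysmall} and~\eqref{eq:weak}, $g/\|g\|\to0$ in the sense of distributions. Testing outside $\{|x|\le r_0\}$ gives $|a|/\|g\|\to0$. Then $\nabla\varphi/\|g\|\to0$ weakly in $L^2$, and strongly in $\bH^{-\eps/3}$ by Rellich's theorem. So $\|g\|_-/\|g\|\to0$, which contradicts~\eqref{eq:garding}. \qed

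\section{Proofs of the statistical properties}\label{sec:proofs2}

The process $(X_{\Delta t})$ solves~\eqref{eq:model} with coefficients $\Delta\cdot b$ and $\Delta^H\sigma$. We may therefore assume that $\Delta=1$.

\subsection{Proof of Proposition~\ref{prop:stoc}}

Let $N=2^j$ and $\tau=\tau_N$. At each time $k=1,\dots,n$, extract the bump of width $\tau_*$, with variable $G_k$. If $N$ is large, extract also the bump of width $\tau$, with variable $G_k'$; otherwise set $G_k'=0$. Let $\cG_k$ be generated by $W^\circ$ and $(G_i,G_i')_{i\le k}$, so that $X_k$ is $\cG_k$-measurable. With $\Phi(x)=K_j(\cdot-x)\in L^2$, define
\[
Z_j=\frac1n\sum_{k=1}^n\big(\Phi(X_k)-\e[\Phi(X_k)|W^\circ]\big),\qquad
U_j=\frac1n\sum_{k=1}^n\e[\Phi(X_k)|W^\circ]-\Pi_jf_b .
\]

\paragraph{Step 1: the term $Z_j$.}
As in \citet{Varvenne} and \citet{BKPV}, we use a martingale decomposition, here conditionally on $W^\circ$. We have $nZ_j=S_n$, where
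\[
S_l=\sum_{i\le l}d_i,\qquad d_i=\sum_{k=i}^n\big(\e[\Phi(X_k)|\cG_i]-\e[\Phi(X_k)|\cG_{i-1}]\big).
\]
For $i<k$, $X_k$ has a bounded density given $\cG_i$, by Lemma~\ref{lem:macro}(i). Hence $\|\e[\Phi(X_k)|\cG_i]\|_2\lesssim1$. Let $\xi_i=1+|G_i|+|G_i'|$. By~\eqref{eq:path}, the $k$th term of $d_i$ is also $O(N^{1+d/2}e^{-\alpha(k-i)}\xi_i)$. Using the smaller of the two bounds for each $k>i$, we get
\[
d_i=\Phi(X_i)+r_i,\qquad\|r_i\|_2\lesssim(1+j)\xi_i .
\]
Put $v=\|K_j\|_2^2\asymp N^d$. Expanding the square gives
\[
\|S_n\|_2^2\le2nv+\Theta,\qquad\Theta=2\sum_i\|r_i\|_2^2+2\Big|\sum_i\langle S_{i-1},d_i\rangle\Big| .
\]

By Burkholder's inequality, all $L^p$ norms of $\|S_i\|_2$ are $O(\sqrt{nv})$. Since $\langle S,\Phi(x)\rangle=(K_j*S)(x)$, the bounded conditional density gives
\[
\e[\langle S_{i-1},d_i\rangle^2|\cG_{i-1}]\lesssim(1+j)^2\|S_{i-1}\|_2^2 .
\]
For $p\ge4$, Rosenthal's inequality for martingales and the condition $N\le n$ now yield
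\[
(\e\,\Theta^p)^{1/p}\lesssim n(1+j)^2+n(1+j)\sqrt v+n^{1/2+1/p}v\lesssim nvN^{-1/4}.
\]
Finally,
\[
n^2(\|Z_j\|_2-\lambda_j)_+^2\le(\|S_n\|_2^2-4nv)_+\le\Theta\one_{\Theta>2nv}\le\Theta^p(2nv)^{1-p}.
\]
The expectation is $O(nvN^{-p/4})$. Taking $p$ large gives the first claim.

\paragraph{Step 2: the term $U_j$.}
Let $e$ be a unit vector of $L^2$ and $\psi_e=K_j*e$. By~\eqref{eq:path}, the centered variable $\langle U_j,e\rangle$ is a Lipschitz function of $W^\circ$ for a weighted supremum norm. The Gaussian Poincar\'e inequality gives
\[
\e\langle U_j,e\rangle^2\le\e\sup_h|D_h\langle U_j,e\rangle|^2,
\]
where $h$ ranges over the unit ball of the Cameron--Martin space of $W^\circ$.

If $\ell$ is a linear combination of increments, such an $h$ satisfies $\ell(h)^2\le\Var\ell(W^\circ)\le\Var\ell(W)$. For $r\in[0,1]$, the covariance matrix of $(W_k-W_{k-r})_{k\le n}$ has absolute row sums $O(n^{1-\beta_H})$. Splitting longer increments, we deduce that for all $r>0$
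\begin{equation}\label{eq:CM}
\sum_{k=1}^n|h(k)-h(k-r)|^2\lesssim(1+r)^2n^{1-\beta_H}.
\end{equation}

Let $A_k(r)=J_{k-r,k}\nabla b(X_{k-r})$. Since $\int_0^\infty A_k(r)\,dr=-I$, formula~\eqref{eq:deriv} gives
\[
D_h\langle U_j,e\rangle=\frac1n\sum_k\int_0^\infty v_k(e,r)\cdot\big(h(k-r)-h(k)\big)\,dr,
\]
where $v_k(e,r)=\e[A_k(r)^\top\nabla\psi_e(X_k)|W^\circ]$. Let $A_k^\circ(r)$ be the value of $A_k(r)$ at $G_k'=0$. By~\eqref{eq:window} and $\Hyp4$,
\[
|A_k(r)-A_k^\circ(r)|\lesssim(\tau e^{-\alpha r}+\one_{r\le\tau})\,\tau^{H\kappa}(1+|G_k'|).
\]
Also $\e[|\nabla\psi_e(X_k)|^2|W^\circ]\lesssim N^2$ by Lemma~\ref{lem:macro}(i). We bound the contribution of $A_k-A_k^\circ$ by Cauchy--Schwarz, and that of $A_k^\circ$ by Lemma~\ref{lem:osc} in the variable $G_k'$. This gives
\[
|v_k(e,r)|\lesssim a(r):=N^{1-\kappa+C\delta}\big(N^{-1/H}e^{-\alpha r}+\one_{r\le\tau}\big).
\]
For bounded $N$ this inequality is immediate.

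Since $v_k(e,r)$ is linear in $e$, we also have $\sum_e|v_k(e,r)|^2\lesssim a(r)^2$, where $e$ runs through an orthonormal basis. By~\eqref{eq:CM} and Minkowski's inequality,
\[
(\e\|U_j\|_2^2)^{1/2}\lesssim n^{-\beta_H/2}\int_0^\infty(1+r)a(r)\,dr\lesssim n^{-\beta_H/2}N^{-\gamma-\kappa+C\delta}.
\]
Choosing $C\delta\le\kappa/2$ concludes the proof. \qed

\subsection{Proof of the oracle inequality and of the upper bound}

The map $\mathcal T(y)=(1-\lambda_j/\|y\|_2)_+y$ is $1$-Lipschitz on $L^2$. It vanishes on the ball of radius $\lambda_j$ and moves points by at most $\lambda_j$. If $\|z\|_2\le\lambda_j$, it follows that $\|\mathcal T(y+z)-y\|_2\le2\min(\|y\|_2,\lambda_j)$. Taking for $z$ the projection of $Z_j$ on that ball, we get
\[
\|\mathcal T(y_j)-\Pi_jf_b\|_2\le2\min(\|\Pi_jf_b\|_2,\lambda_j)+(\|Z_j\|_2-\lambda_j)_++\|U_j\|_2 .
\]
The function on the left has frequency $2^j$. Square, take expectations, multiply by $4^{j\gamma}$ and sum over $2^j\le n$, using Proposition~\ref{prop:stoc}. For $2^j>n$ we have $\|\Pi_jf_b\|_2^2\lesssim1\le2^{jd}/n$, so the omitted blocks are also covered. This proves Theorem~\ref{thm:oracle}.

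If $b\in\kB(s,\Lambda)$, then $\|\Pi_jf_b\|_2\lesssim2^{-j(s+\gamma)}$ by Theorem~\ref{thm:reg}. Splitting the sum at $2^j\asymp n^{1/(2s+2\gamma+d)}$ gives $\e\|\hat f-f_b\|_{\bH^\gamma}^2\lesssim\phi_n(s)^2$. By Theorem~\ref{thm:stab} and~\eqref{eq:bhat},
\[
\|\hat b-b\|\lesssim\|f_{\hat b}-f_b\|_{\bH^\gamma}\le2\|\hat f-f_b\|_{\bH^\gamma}+1/n .
\]
The upper bound of Theorem~\ref{thm:main} follows. \qed

\subsection{Proof of the lower bound}

Let $\lambda=(\alpha+L)/2$.

\paragraph{Step 1: the term $n^{H-1}$.}
Compare the drifts $-\lambda x$ and $-\lambda(x-\mu)$, which belong to $\kB(s,\Lambda)$ for small $\mu\in\R^d$. Their stationary solutions differ by the constant $\mu$. On $[0,n]$, the second one thus coincides with the solution for the first drift and the noise $W+h$, where $h'=\mu(\zeta_{0,2n}'+\lambda\zeta_{0,2n})$. The Cameron--Martin norm of $h$ is comparable to $|h|_{H+1/2}\lesssim|\mu|n^{1-H}$. For $|\mu|=cn^{H-1}$, the Kullback divergence between the two laws of the sample is therefore $O(c^2)$. The two-point method \citep[Theorem~2.2]{Tsybakov} gives a lower bound of order $n^{H-1}$.

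\paragraph{Step 2: a cube of drifts.}
Let $N=n^{1/(2s+2\gamma+d)}$, and let $m\ge1/(\kappa H^2)$ be an even integer. Take a nonzero smooth $\Psi$ supported in the unit ball, and put $g_*=(\dv\nabla)^{m/2}\nabla\Psi$. Choose about $N^d$ disjoint balls $O_\nu\subset\{|x|<r_0\}$, with centers $x_\nu$ and radius $1/N$. For $\omega_\nu\in[0,1]$, set
\[
b_\omega(x)=-\lambda x+\rho\sum_\nu\omega_\nu g_\nu(x),\qquad g_\nu(x)=g_*(N(x-x_\nu)),\qquad\rho=cN^{-s}.
\]
For $c$ small, $b_\omega\in\kB(s,\Lambda)$. Moreover
\begin{equation}\label{eq:nearlinear}
\nabla b_\omega+\lambda I\in\eta\,\cS_N,\qquad\text{where }\eta=N^{-\kappa}.
\end{equation}
We will show that, for neighboring vertices of the cube, the squared Hellinger distance between the laws of the sample is $O(c^2)$. For $c$ small, Assouad's lemma \citep[Theorem~2.12]{Tsybakov} then bounds the squared minimax risk from below by a multiple of $\rho^2\sum_\nu\|g_\nu\|_2^2\asymp N^{-2s}$. This is the required order.

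\paragraph{Step 3: reduction to a Markov chain.}
Extract all dyadic bumps of width at least $N^{-1/H}$ that are supported in one of the intervals $(k-1,k)$, $1\le k\le n$. We reveal $W^\circ$ together with the sample. This can only increase the Hellinger distance, and the law of $W^\circ$ does not depend on $\omega$. Given $W^\circ$, the value $X_0$ is deterministic and $(X_k)_{k\le n}$ is a Markov chain.

Fix $\nu$ and the other coordinates of $\omega$, and let $\theta=\omega_\nu$ vary in $[0,1]$. Consider one transition, with time shifted to $[0,1]$. Let $\e'$ denote expectation given $W^\circ$ and the starting point. Let $z_0$ be the coefficient of $\zeta_0:=\zeta_{1/2,1/4}$ in the noise, and $G_0$ the corresponding standard Gaussian variable. By~\eqref{eq:deriv} and~\eqref{eq:nearlinear},
\[
\partial_{z_0}X_1=-c_1I+O(\eta),\qquad c_1=\lambda\int_0^1e^{-\lambda(1-u)}\zeta_0(u)\,du>0 .
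\]
For large $n$, the map $z_0\mapsto x=X_1$ is thus a diffeomorphism. Let $q$ be the density of $X_1$ given all the other variables. As in Lemma~\ref{lem:macro}(iii),
\begin{equation}\label{eq:onevar}
|\nabla_x(Fq)|\lesssim N(1+|G_0|)\,q\qquad\text{for }F\in\cS_N .
\end{equation}
The transition density $\pi=\e'q$ is positive and $C^1$ in $\theta$. With the starting point fixed,
\[
\partial_\theta\pi=\rho\int_0^1r_t\,dt,\qquad
r_t(x)=-\dv\Big(\pi(x)\,\e'\big[J_{t,1}\,g_\nu(X_t)\,\big|\,X_1=x\big]\Big).
\]
In the first transition, the starting point also depends on $\theta$, with derivative $O(\rho)$. By~\eqref{eq:onevar} with $F=J_{0,1}$, this adds to the score a term whose $L^2$ norm is $O(\rho N)$.

We claim that, for each transition and under the full stationary law,
\begin{equation}\label{eq:claim}
\int_0^1\Big(\e\big|(r_t/\pi)(X_1)\big|^2\Big)^{1/2}dt\lesssim N^{-\gamma-d/2}.
\end{equation}
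The scores of the successive transitions are martingale differences. Granting~\eqref{eq:claim}, the Fisher information therefore satisfies
\[
\mathcal I(\theta)\lesssim\rho^2\big(N^2+nN^{-2\gamma-d}\big)\lesssim c^2 .
\]
The squared Hellinger distance is at most $\frac14\int_0^1\mathcal I(\theta)\,d\theta$. It only remains to prove~\eqref{eq:claim}.

\paragraph{Step 4: proof of~\eqref{eq:claim}.}
Let $\bar t=\min(t,1-t)$. We show that
\begin{equation}\label{eq:rt}
|r_t(x)|\lesssim N\eps_t\,\pi(x)\,\e'\big[\one_{O_\nu}(X_t)(1+|G|)^{m+1}\,\big|\,X_1=x\big],
\end{equation}
where $G$ consists of one or two of the extracted variables, and the numbers $\eps_t$ satisfy $\int_0^1\eps_t\,dt\lesssim N^{-1/H}$. If $\bar t\le8N^{-1/H}$, then~\eqref{eq:rt} holds with $\eps_t=1$. This follows from~\eqref{eq:onevar} with $F=J_{t,1}g_\nu(X_t)$, which vanishes together with its gradient when $X_t\notin O_\nu$.

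Otherwise, let $\tau$ be the largest number $2^{-l}$ not exceeding $\min(\bar t/4,N^{\kappa-1/H})$. Then $\tau\ge N^{-1/H}$, and one of the extracted functions $\zeta_1=\zeta_{u,\tau}$ equals $1$ at $t$. Let $z_1$ be its coefficient, $G_1$ the corresponding standard variable, and $G=(G_0,G_1)$. Freeze the other variables and consider the map
\[
(z_0,z_1)\mapsto(x,y)=(X_1,X_t).
\]
By~\eqref{eq:deriv}, $\partial_{z_1}X_r-\zeta_1(r)I\in\tau\cS_N$ for $r\in[0,1]$. The Jacobian matrix $D$ belongs to $\cS_N$ and equals
\[
\begin{pmatrix}-c_1I&0\\ c_2(t)I&I\end{pmatrix}+O(\eta+\tau),
\]
where $c_2(t)$ is bounded and does not depend on $(z_0,z_1)$. The map is therefore a diffeomorphism, and $D^{-1}\in\cS_N$. From now on we use $(x,y)$ as coordinates.

Call $F\in\cS_N$ \emph{flat} if $\partial_yF\in N\eta\tau\,\cS_N$. Sums and products of flat functions are flat. Differentiating $X_1=x$ in $y$ gives $\partial_yz_0\in\tau\cS_N$, and hence $\partial_yX_r\in(\tau+\zeta_1(r))\cS_N$. By~\eqref{eq:nearlinear},
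\[
\partial_y\big[\nabla b_\omega(X_r)\big]\in N\eta\,(\tau+\zeta_1(r))\,\cS_N .
\]
Since $\int\zeta_1\le2\tau$, Duhamel's formula shows that $J_{u,r}$ is flat for $0\le u\le r\le1$. Then~\eqref{eq:deriv} shows that $D$ is flat. So are $D^{-1}$ and $1/|\det D|$.

The density $q(x,y)$ of $(X_1,X_t)$ is proportional to $e^{-|G|^2/2}/|\det D|$. Here $\tau^H\partial_yG$ is flat, and $\partial_xG\in N\cS_N$ because $\tau^{-H}\le N$. By induction on $k$, every derivative of order $k$ in $y$ of $J_{t,1}q$ equals $q$ times a polynomial of degree at most $k$ in $G$, whose coefficients have the form
\[
\tau^{-kH}F+N^k\eta\tau F',\qquad F\text{ flat},\quad F'\in\cS_N .
\]
One more derivative in $x$ gives
\[
\big|\partial_x\partial_y^m(J_{t,1}q)\big|\lesssim N^{m+1}\eps_t\,(1+|G|)^{m+1}q,\qquad\eps_t=(N\tau^H)^{-m}+\eta\tau .
\]
Now $r_t$ is the average, over the frozen variables, of $-\dv_x\int J_{t,1}\,g_\nu(y)\,q(x,y)\,dy$. Also
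\[
g_\nu=N^{-m}(\dv\nabla)^{m/2}\big[(\nabla\Psi)(N(\cdot-x_\nu))\big].
\]
Integrating by parts $m$ times in $y$ proves~\eqref{eq:rt}. By the choice of $m$ and $\tau$,
\[
\int_0^1\eps_t\,dt\lesssim N^{-1/H}+\int_{N^{-1/H}}^\infty(Nt^H)^{-m}dt+N^{-mH\kappa}+\eta N^{\kappa-1/H}\lesssim N^{-1/H}.
\]

Finally, Lemma~\ref{lem:split} allows us to extract from $W^\circ$ one further bump, with center $t$ and width $\tau_*$, without changing the joint law of $W^\circ$ and the $G_i$. By Lemma~\ref{lem:macro}(i), $X_t$ then has a bounded density given $G$. Hence
\[
\e\big[\one_{O_\nu}(X_t)(1+|G|)^{2m+2}\big]\lesssim N^{-d}.
\]
By~\eqref{eq:rt} and Jensen's inequality, the left-hand side of~\eqref{eq:claim} is $O(N^{1-1/H-d/2})=O(N^{-\gamma-d/2})$. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{99}
\small

\bibitem[Amorino et~al.(2024)]{ANPS}
Amorino, C., Nualart, E., Panloup, F. and Sieber, J. (2024). Fast convergence rates for estimating the stationary density in SDEs driven by a fractional Brownian motion with semi-contractive drift. arXiv:2408.15904.

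\bibitem[Anzeletti et~al.(2025)]{AGRT}
Anzeletti, L., Galeati, L., Richard, A. and Tanr\'e, E. (2025). On the density of singular SDEs with fractional noise and applications to McKean--Vlasov equations. arXiv:2506.11900.

\bibitem[Bahouri et~al.(2011)]{BCD}
Bahouri, H., Chemin, J.-Y. and Danchin, R. (2011). \emph{Fourier Analysis and Nonlinear Partial Differential Equations}. Springer.

\bibitem[Bertin et~al.(2020)]{BKPV}
Bertin, K., Klutchnikoff, N., Panloup, F. and Varvenne, M. (2020). Adaptive estimation of the stationary density of a stochastic differential equation driven by a fractional Brownian motion. arXiv:2003.05167.

\bibitem[Cai(1999)]{Cai}
Cai, T.~T. (1999). Adaptive wavelet estimation: a block thresholding and oracle inequality approach. \emph{Ann. Statist.} 27.

\bibitem[Comte and Marie(2019)]{CM}
Comte, F. and Marie, N. (2019). Nonparametric estimation in fractional SDE. \emph{Stat. Inference Stoch. Process.} 22.

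\bibitem[Gobet et~al.(2004)]{GHR}
Gobet, E., Hoffmann, M. and Rei\ss, M. (2004). Nonparametric estimation of scalar diffusions based on low frequency data. \emph{Ann. Statist.} 32.

\bibitem[Guggenberger et~al.(2021)]{GCM}
Guggenberger, T., Chechkin, A. and Metzler, R. (2021). Fractional Brownian motion in superharmonic potentials and non-Boltzmann stationary distributions. \emph{J. Phys. A} 54, 29LT01.

\bibitem[Hairer(2005)]{Hairer}
Hairer, M. (2005). Ergodicity of stochastic differential equations driven by fractional Brownian motion. \emph{Ann. Probab.} 33.

\bibitem[Hohenberg and Kohn(1964)]{HK}
Hohenberg, P. and Kohn, W. (1964). Inhomogeneous electron gas. \emph{Phys. Rev.} 136, B864.

\bibitem[Li et~al.(2022)]{LPS}
Li, X.-M., Panloup, F. and Sieber, J. (2022). On the (non-)stationary density of fractional-driven stochastic differential equations. arXiv:2204.06329.

\bibitem[Nickl(2022)]{Nickl}
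Nickl, R. (2022). Consistent inference for diffusions from low frequency measurements. arXiv:2210.13008.

\bibitem[Panloup et~al.(2019)]{PTV}
Panloup, F., Tindel, S. and Varvenne, M. (2019). A general drift estimation procedure for stochastic differential equations with additive fractional noise. arXiv:1903.10769.

\bibitem[Romito(2018)]{Romito}
Romito, M. (2018). A simple method for the existence of a density for stochastic evolutions with rough coefficients. \emph{Electron. J. Probab.} 23.

\bibitem[Saussereau(2014)]{Saussereau}
Saussereau, B. (2014). Nonparametric inference for fractional diffusion. \emph{Bernoulli} 20.

\bibitem[Stefanov and Uhlmann(2009)]{SU}
Stefanov, P. and Uhlmann, G. (2009). Linearizing non-linear inverse problems and an application to inverse backscattering. \emph{J. Funct. Anal.} 256.

\bibitem[Tsybakov(2009)]{Tsybakov}
Tsybakov, A.~B. (2009). \emph{Introduction to Nonparametric Estimation}. Springer.

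\bibitem[Varvenne(2019)]{Varvenne}
Varvenne, M. (2019). Concentration inequalities for stochastic differential equations with additive fractional noise. \emph{Electron. J. Probab.} 24.

\end{thebibliography}

\end{document}
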